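\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Codimension one collapse on the K3 surface]{ALF gravitational instantons and the structure of codimension one collapse on the $K3$ surface}
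\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all rescaled limits of an arbitrary sequence of hyperk\"ahler metrics on the K3 surface that collapses to a $3$--dimensional space $T^3/\Z_2$. The periods single out $16$ points of $T^3/\Z_2$. The curvature concentrates with equal weights at these points and at the $8$ orbifold points, and the rates at which the $24$ points collide determine the whole tree of ALF and ALE bubbles. Every pattern of collisions occurs. In particular, the conditions in Foscolo's gluing theorem are necessary as well as sufficient.

We also show that, with no assumption on the collapsed limit, an ALF gravitational instanton is a bubble of hyperk\"ahler metrics on the K3 surface if and only if its second Betti number is at most $18$.
\end{abstract}

\maketitle

\section{Introduction}

Hyperk\"ahler metrics on the K3 surface exist by Yau's theorem and are parametrised by their periods. Neither fact says what a metric looks like when its periods tend to infinity and it collapses. Most of the detailed information comes from gluing constructions. Gross--Wilson \cite{GW} and Chen--Viaclovsky--Zhang \cite{CVZ} constructed families with $2$--dimensional limits, and Hein--Sun--Viaclovsky--Zhang \cite{HSVZ} families with $1$--dimensional limits.

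Families with $3$--dimensional limits were constructed by Foscolo \cite{Fo}. He fixes a flat orbifold $T^3/\Z_2$, distinct punctures on it, and smooth ALF gravitational instantons, $8$ of dihedral and at most $16$ of cyclic type, with total Euler characteristic $24$. He then produces collapsing metrics with exactly these bubbles. He suggested that colliding punctures should lead to trees of ALF and ALE spaces, and asked how far his examples are typical of all sequences with a $3$--dimensional limit.

The limit spaces of arbitrary sequences are now understood. Sun--Zhang \cite{SZ} classified them, and proved that every $3$--dimensional limit is a flat orbifold $T^3/\Z_2$. Ouyang--Tian \cite{OT}, confirming a conjecture of Odaka--Oshima \cite{OO}, showed that the limit can be read off from the periods. These results do not say where the curvature concentrates or which bubbles form. For non-collapsing polarised families, Tazoe \cite{Ta} has expressed the ALE bubbles in terms of periods, as conjectured by de Borbon and Spotti. We solve the corresponding problem for collapse to dimension $3$.

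\begin{theorem}\label{thm:main}
Let $g_\nu$ be hyperk\"ahler metrics on the K3 surface which converge in the Gromov--Hausdorff sense to a compact $3$--dimensional space. Along a subsequence, the periods of $g_\nu$ determine numbers $\epsilon_\nu\to0$, flat $3$--tori $\T_\nu\to\T$ and points $x^\nu_1,\dots,x^\nu_{16}\in\T_\nu/\Z_2$ with limits $x_1,\dots,x_{16}$, such that the following holds.
\begin{enumerate}
\item The limit space is $\T/\Z_2$. If $q_1,\dots,q_8$ are its singular points, then
\[
\frac{1}{8\pi^2}|\Rm_{g_\nu}|^2\,dv_{g_\nu}\longrightarrow\sum_{j=1}^8\delta_{q_j}+\sum_{a=1}^{16}\delta_{x_a}.
\]
\item Group the $24$ points $q_j,x_a^\nu$ into clusters of size $O(\epsilon_\nu)$. The pointed limits of $\epsilon_\nu^{-2}g_\nu$ are $\R^3\times S^1$ and one ALF orbifold for each cluster. This orbifold has type $D_m$ if the cluster consists of some $q_j$ and $m$ further points, and type $A_{k-1}$ if it consists of $k$ of the points $x_a^\nu$. Its parameters are the rescaled positions of the points in the cluster.
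\item At scales $r_\nu\ll\epsilon_\nu$ the limits are $\R^4$ and ALE orbifolds of type $A$ or $D$, explicitly determined by the $x_a^\nu$. At scales $\epsilon_\nu\ll r_\nu\ll1$ they are $\R^3$ and $\R^3/\Z_2$.
\end{enumerate}
Conversely, all sequences $\epsilon_\nu\to0$, $\T_\nu\to\T$ and all configurations of $16$ distinct points $x_a^\nu\in\T_\nu/\Z_2$ occur for large $\nu$.
\end{theorem}

Theorem \ref{thm:precise} gives the full statement. In particular, a collection of non-flat ALF spaces with a common asymptotic fibre length is the full collection of ALF bubbles of a sequence with $3$--dimensional limit \emph{if and only if} exactly $8$ of them are dihedral and their Euler characteristics add up to $24$. The same holds for ALF orbifolds if we use the Euler characteristics of their smoothings. No ALE space of type $E_6$, $E_7$ or $E_8$ can appear.

Thus collapse to dimension $3$ produces exactly the ALF spaces of types $A_k$, $k\leq15$, and $D_m$, $m\leq16$. If all sequences are allowed, the sharp bound is as follows.

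\begin{theorem}\label{thm:18}
A smooth ALF gravitational instanton $M$ is a pointed limit of hyperk\"ahler metrics on the K3 surface if and only if $b_2(M)\leq18$.
\end{theorem}

The proof of Theorem \ref{thm:main} has three ingredients. First, at the scale of the collapsing circle the gluing problem can be solved in unweighted Sobolev spaces, with constants that depend only on local geometry. The punctures may therefore collide at any rate. Secondly, we compute the integral homology and the periods of the glued manifolds. They approximate every period point near the relevant cusp of the period domain. Thirdly, we prove a stability estimate, independent of the diameter and of the curvature: non-collapsed metrics with nearby periods are close as metric spaces. This transfers information from the glued metrics to arbitrary ones, without any gluing along degenerating ALF spaces.

\begin{remark*}
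The approximate metrics are those of \cite{Fo} with moving punctures. The description by $16$ points and $8$ fixed points is familiar in string theory, see Sen \cite{Se}; a local version was made rigorous by Schroers--Singer \cite{SS}. The existence part of Theorem \ref{thm:18} adapts the approximate metrics of \cite{GW,CVZ}, and the last section of \cite{CVZ} already discusses further bubbles obtained by varying their parameters.
\end{remark*}

\begin{remark*}
The preprint \cite{OT} is used once, to identify the cusp approached by a sequence with $3$--dimensional limit (Theorem \ref{thm:OT}). Theorems \ref{thm:18} and \ref{thm:precise} do not depend on it. We do not classify the bubble trees of sequences with $1$-- or $2$--dimensional limit.
\end{remark*}

\subsection*{Plan of the paper}
Section \ref{sec:triples} contains the two analytic results. Section \ref{sec:ALF} collects facts about ALF spaces, and Section \ref{sec:points} extracts the $16$ points from the periods. In Section \ref{sec:glue} we construct the glued metrics and compute their periods. Theorem \ref{thm:main} is proved in Section \ref{sec:limits} and Theorem \ref{thm:18} in Section \ref{sec:18}.

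\section{Definite triples and periods}\label{sec:triples}

A triple $\omega=(\omega_1,\omega_2,\omega_3)$ of $2$--forms on an oriented $4$--manifold is \emph{definite} if $\frac12\omega_i\wedge\omega_j=Q_{ij}\,\mu$ for a volume form $\mu$ and a positive definite matrix $Q$. We normalise $\det Q=1$. There is then a unique metric with volume form $\mu$ for which the $\omega_i$ are self-dual. The triple is \emph{hyperk\"ahler} if it is closed and $Q=\id$. We normalise $|\Rm|$ so that a closed Ricci-flat $4$--manifold has energy $\int|\Rm|^2=8\pi^2\chi$.

\subsection{The deformation problem}
We use Donaldson's formulation \cite{Do}, as in \cite[\S2]{Fo}. The constants below do not depend on the diameter, the volume or the first eigenvalue. We write $H^4$ for the Sobolev space of tensors with four derivatives in $L^2$.

\begin{prop}\label{prop:perturb}
For every $K$ there are $\sigma,C>0$ with the following property. Let $\omega$ be a closed definite triple on a closed connected $4$--manifold $M$, with injectivity radius at least $1/K$ and $|\nabla^l\Rm|+|\nabla^l\omega|\leq K$ for $l\leq10$. If $\|Q-\id\|_{H^4}\leq\sigma$, then there is a hyperk\"ahler triple $\omega'$ with the same volume form, spanning the same subspace of $H^2(M;\R)$, such that $\|\omega'-\omega\|_{H^4}\leq C\|Q-\id\|_{H^4}$.
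\end{prop}

\begin{proof}
The form $\omega_1$ is symplectic with trivial canonical bundle, so $b^+(M)\leq3$ by a theorem of Bauer \cite{Ba} and Li \cite{Li}. Hence the $\omega_i$ span the space $\mathcal H^+$ of self-dual harmonic forms.

Write a self-dual form as $\eta=d^+a+\zeta$ with $\zeta\in\mathcal H^+$, and set $S\eta=d^-a$. By Stokes' theorem $\|d^-a\|_{L^2}=\|d^+a\|_{L^2}\leq\|\eta\|_{L^2}$. So $S$ is well defined and has norm at most $1$ on $L^2$. Moreover $\eta+S\eta=da+\zeta$ is closed. The operator $d$ has injective symbol on anti-self-dual forms, so summing local elliptic estimates gives
\[
\|S\eta\|_{H^4}\leq C\big(\|dS\eta\|_{H^3}+\|S\eta\|_{L^2}\big)\leq C\|\eta\|_{H^4}.
\]
In the same way $H^4$ embeds in $C^1$ and is an algebra. All constants depend only on $K$.

We look for $\omega'=\omega+A\omega+S(A\omega)$, where $A$ is a symmetric matrix of functions. Put $E=Q-\id$ and $q(A)_{ij}=\frac12S(A\omega)_i\wedge S(A\omega)_j/\mu$. The equation $\frac12\omega_i'\wedge\omega_j'=\delta_{ij}\mu$ reads
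\[
A=-\tfrac12\big(E+AE+EA+AQA+q(A)\big).
\]
For small $\sigma$ the right-hand side is a contraction of the ball of radius $\|E\|_{H^4}$ in $H^4$. Its fixed point gives $\omega'=\omega+da+\zeta$, where we may assume $d^*a=0$. The equation expresses $A$ pointwise as a smooth function of $d^-a$. Thus $a$ solves a smooth first order system, which is elliptic because $d^-a$ is small. Hence $\omega'$ is smooth.
\end{proof}

\subsection{Dependence of the metric on its periods}
Let $X$ be the K3 manifold and $L=H_2(X;\Z)$, identified with $H^2(X;\Z)$. A \emph{root} is an element of $L$ of square $-2$. We write $\omega(\alpha)\in\R^3$ for the periods of a closed triple on $\alpha\in L_\R$. Let $\Gr$ be the symmetric space of positive $3$--planes in $L_\R$. A hyperk\"ahler metric $g$ determines the plane $P(g)\in\Gr$ spanned by its triple. We use the following classical facts, see \cite[Chapter VIII]{BHPV} and \cite[Chapter 12]{Be}.
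\begin{itemize}
\item (Surjectivity) The planes $P(g)$ are exactly those orthogonal to no root. The excluded set is a locally finite union of submanifolds of codimension $3$.
\item (Torelli) If $g,g'$ have the same volume, a lattice isometry taking $P(g)$ to $P(g')$ is induced, up to sign, by a Riemannian isometry.
\item (Deformations) A smooth path $P_t$ of such planes starting at $P(g_0)$ lifts to a piecewise smooth path of hyperk\"ahler metrics $g_t$ of constant volume $V$, with $\dot g_t$ trace-free and divergence-free. Then $\dot g_t\in\mathcal H^-\otimes\mathcal H^+$, and $\|\dot g_t\|_{L^2}$ is a universal multiple of $V^{1/2}|\dot P_t|$.
\end{itemize}
For two hyperk\"ahler metrics on $X$ of the same volume $V$ we set
\[
\ell(g_0,g_1)=V^{1/2}\,d_\Gr\big(P(g_0),P(g_1)\big).
\]
This quantity scales like an area.

A map $F$ between metric spaces is a \emph{$\delta$--isometry} if its image is $\delta$--dense and
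\[
|d(Fx,Fy)-d(x,y)|\leq\delta\,\big(1+d(x,y)\big).
\]
At the cost of multiplying a small $\delta$ by a universal constant, such maps can be composed, inverted and passed to pointed Gromov--Hausdorff limits.

\begin{prop}\label{prop:stable}
Let $g_0,g_1$ be hyperk\"ahler metrics on $X$ of equal volume and let $\ell=\ell(g_0,g_1)$. Assume that all unit balls of $g_0$ have volume at least $v$. After pulling back one of the metrics by a diffeomorphism acting as $\pm1$ on $L$, they have the same volume form $\mu$ and the following holds.
\begin{enumerate}
\item There is a universal $c>0$ such that, if $\ell\leq cv\delta^6$ with $\delta\leq1$, then all unit balls of $g_1$ have volume at least $v/512$, and there is a $\delta$--isometry $F\colon(X,g_0)\to(X,g_1)$ with $d_{g_0}(x,Fx)\leq\delta$ for all $x$.
\item Let $U=\{x:|\Rm_{g_0}|\leq1\text{ on }B_{g_0}(x,1)\}$. There are $\ell_0,s,C>0$, depending only on $v$, such that if $\ell\leq\ell_0$ then $|g_1-g_0|_{g_0}\leq C\ell$ on the $s$--neighbourhood of $U$ in $(X,g_0)$, and
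\[
\Big|\int\phi\,|\Rm_{g_1}|^2\mu-\int\phi\,|\Rm_{g_0}|^2\mu\Big|\leq C\ell
\]
for every function $\phi$ with $|d\phi|_{g_0}\leq1$ and $d\phi=0$ outside $U$.
\end{enumerate}
\end{prop}

The proof uses a form of the segment inequality of Cheeger--Colding \cite{CC}. Integral estimates of this kind were used to control the distortion of flows by Kapovitch--Wilking \cite{KW}.

\begin{proof}
By the three facts above we may join $g_0$ to $g_1$ by hyperk\"ahler metrics $g_t$ with a fixed volume form $\mu$ and $\int_0^1\|\dot g_t\|_{L^2}\,dt\leq C\ell$. Write $d_t$ and $B_t$ for their distances and balls, and put $D_t=\min\{d_t,2\}$.

(1) For almost all $(t,x,y)$ we have $|\partial_td_t(x,y)|\leq\int_\gamma|\dot g_t|$, where $\gamma$ is the minimal $g_t$--geodesic from $x$ to $y$. Apply the Cauchy--Schwarz inequality, Bishop's bound $r^3$ for the volume element in polar coordinates, and the invariance of the measure on the unit tangent bundle $SX$ under the geodesic flow. This gives
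\[
\int_{X\times X}|\partial_tD_t|^2\leq2\int_{SX}\int_0^2r^3\int_0^r|\dot g_t|^2(\gamma_u(s))\,ds\,dr\,du=C\|\dot g_t\|_{L^2}^2 .
\]
So $\Delta=\int_0^1|\partial_tD_t|\,dt$ satisfies $\|\Delta\|_{L^2(X\times X)}\leq E:=C\ell$, and $|D_t-D_0|\leq\Delta$ for all $t$. The set
\[
G=\Big\{x:\int_X\Delta(x,\cdot)^2\mu\leq E\Big\}
\]
has $\mu(X\setminus G)\leq E$.

Put $\eta=\delta/100$ and choose $c$ so that $4E\leq v\eta^6$. By Bishop--Gromov, $g_0$--balls of radius $\eta$ have volume at least $v\eta^4$. Hence $G$ is $\eta$--dense for $d_0$. For $x\in G$ the set $N_x=\{\Delta(x,\cdot)>\eta\}$ has volume at most $v\eta^4/4$. Given $x,y\in G$ we can therefore pick $z\in B_0(y,\eta)\setminus(N_x\cup N_y)$, and the triangle inequality gives
\begin{equation}\label{eq:good}
|D_t(x,y)-D_0(x,y)|\leq4\eta .
\end{equation}

For $y\in G$ the ball $B_t(y,\frac12)$ contains $B_0(y,\frac14)\setminus N_y$, so it has volume at least $v/512$. If some $z$ had $d_t(z,G)=\eta$, then Bishop--Gromov would give $\mu(B_t(z,\eta))\geq v\eta^4/512>E$, which is impossible. Since $X$ is connected, $G$ is $\eta$--dense for $d_t$. The volume bound follows.

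Now divide a minimal geodesic of $g_0$ or $g_t$ into segments of length at most $1$, move their endpoints into $G$, and apply \eqref{eq:good}. We obtain $|d_t-d_0|\leq6\eta(1+d_0)$ on $G\times G$. Let $F\colon X\to G$ fix $G$ and move points by at most $\eta$ in $d_0$. It is a $\delta$--isometry from $g_0$ to $g_t$ for every $t$.

(2) The injectivity radius of $g_0$ on $U$ is bounded below in terms of $v$. Given $\varepsilon>0$, there is thus $s=s(v,\varepsilon)$ such that $B_0(x,100s)$ is $\varepsilon s$--close to a Euclidean ball for all $x\in U$. Apply (1) with $\delta=\varepsilon s$. Then $B_t(Fx,90s)$ is $C\varepsilon s$--close to a Euclidean ball for all $t$. For a small universal $\varepsilon$, the results of Colding \cite{Co} and Anderson \cite{An2} bound the curvature and injectivity radius of $g_t$ on $B_t(Fx,20s)$ in terms of $s$. Since $\dot g_t$ is built from harmonic forms, elliptic estimates give
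\begin{equation}\label{eq:local}
\big(|\dot g_t|^2+|\nabla\dot g_t|^2\big)(z)\leq C\int_{B_t(z,s)}|\dot g_t|^2\mu\qquad\text{for }z\in B_t(Fx,10s).
\end{equation}
As long as $B_0(x,s)\subset B_t(Fx,10s)$, integration in $t$ yields $e^{-C\ell}g_0\leq g_t\leq e^{C\ell}g_0$ on $B_0(x,s)$. For small $\ell$ this implies $B_0(x,s)\subset B_t(Fx,5s)$. By continuity the inclusion and the estimate hold for all $t\in[0,1]$.

Finally, the curvature is anti-self-dual, so $|\Rm|^2\mu$ is a constant multiple of $\operatorname{tr}(\Rm\wedge\Rm)$. The $t$--derivative of the latter is $2\,d\operatorname{tr}(\dot\nabla\wedge\Rm)$. Therefore
\[
\Big|\frac{d}{dt}\int\phi\,|\Rm_{g_t}|^2\mu\Big|\leq C\|\Rm_{g_t}\|_{L^2(X)}\|\nabla\dot g_t\|_{L^2(U)}\leq C\|\dot g_t\|_{L^2(X)} .
\]
In the last step we used $\chi(X)=24$ and integrated \eqref{eq:local} over $U$.
\end{proof}

\section{ALF gravitational instantons}\label{sec:ALF}

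\subsection{The Gibbons--Hawking ansatz}
A \emph{monopole} on a flat $3$--manifold consists of a harmonic function $h$ and a connection $\theta$ on a principal $\R/2\pi\Z$--bundle, with $d\theta=*dh$. Where $h>0$ it defines the hyperk\"ahler structure
\begin{equation}\label{eq:GH}
\omega_i=dx_i\wedge\theta+h\,{*dx_i},\qquad g=h\,|dx|^2+h^{-1}\theta^2 .
\end{equation}
The preimage of a path $\gamma$ has periods $2\pi\int_\gamma dx$. A singularity $h\sim n/2|x|$ has \emph{charge} $n$. A singularity of charge $1$ is filled in smoothly by one point. A monopole is \emph{symmetric} if $h$ is even and $x\mapsto-x$ is lifted to an involution of the bundle taking $\theta$ to $-\theta$. In that case \eqref{eq:GH} descends to the quotient. The \emph{model of charge $n$} is the triple $\omega^{(n)}$ given by $h=1+n/2\rho$, where $\rho=|x|$.

\subsection{Families of ALF gravitational instantons}
We normalise the asymptotic length of the fibres to be $2\pi$. By Minerbe \cite{Mi} and Chen--Chen \cite[Theorems 1.1--1.3 and Corollary 1.4]{ChCh}, the smooth ALF spaces other than $\R^3\times S^1$ form the following connected families; see also \cite[\S3]{Fo}.

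\emph{Type $A_{k-1}$, $k\geq1$.} For $\xi\in(\R^3)^k$ let $N(\xi)$ be given by \eqref{eq:GH} with $h=1+\sum_a1/2|x-\xi_a|$. It is an orbifold depending continuously on $\xi$. We call $\xi$ \emph{non-degenerate} if the $\xi_a$ are distinct. Then $N(\xi)$ is smooth and simply connected, with $\chi=k$ and $b_2=k-1$. Its charge is $n=k$.

\emph{Type $D_m$, $m\geq0$.} Here $\chi=m+1$, $b_2=m$ and the charge is $n=2m-4$. For $m=0$ this is the Atiyah--Hitchin manifold. It has $\pi_1=\Z_2$ and its double cover has type $D_1$. For $m\geq1$ the manifold is simply connected and its second homology is the lattice
\[
D_m=\Big\{\sum n_ae_a: n_a\in\Z,\ \sum n_a\text{ even}\Big\},\qquad e_a\cdot e_b=-\delta_{ab}.
\]
For $m\geq3$ it is diffeomorphic to the minimal resolution of the $D_m$ singularity. Call $\xi\in(\R^3)^m$ \emph{non-degenerate} if $\xi_a\neq\pm\xi_b$ for $a\neq b$. The family contains one space $M(\xi)$ with periods $\omega(e_a)=2\pi\xi_a$ for each non-degenerate $\xi$.

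The end of such a space is identified with the model of charge $n$, modulo the involution in the dihedral case, in such a way that
\begin{equation}\label{eq:decay}
\omega=\omega^{(n)}+da,\qquad|\nabla^la|=O(\rho^{-2-l});
\end{equation}
see \cite[\S4]{ChCh} and \cite[\S5.2]{Fo}. The boundary term in the Chern--Gauss--Bonnet formula tends to zero, so the energy is $8\pi^2\chi$. The spaces $M(\xi)$ for degenerate $\xi$ will be obtained as limits in Section \ref{sec:limits}.

Let $M$ be a $D_m$ space truncated along a large level set $\Sigma$ of $\rho$. Then $\Sigma$ is a circle bundle over $\RP^2$, with
\[
\pi_1(\Sigma)=\langle f,s\mid sfs^{-1}=f^{-1},\ s^2=f^{m-2}\rangle,
\]
where $f$ is the fibre. So $H_1(\Sigma)$ has order $4$, and $\{0,f\}$ is the kernel of the map to $H_1(\RP^2)$. We call the other two classes \emph{odd}. Rotation of the fibres by $\pi$ commutes with the involution, and so defines a symmetry $\iota$ of the model end.

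\begin{lemma}\label{lem:Dm}
\begin{enumerate}
\item The map $\iota$ fixes $f$ and exchanges the two odd classes.
\item Some class in $H_2(M,\Sigma)$ has odd boundary.
\item For $m\geq1$ the marking of the family can be chosen so that the elements $e_a$ of $H_2(M,\Sigma)=D_m^*$ have boundary $f$. We always make this choice.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Lift an odd loop to a path in the double cover, and rotate the path through the angles in $[0,\pi]$. The involution reverses the fibres. So in $\Sigma$ the two endpoints trace complementary halves of a fibre, and the class changes by $f$.

(2) For $m\geq1$ the boundary map is onto. For $m=0$ the fibre generates $H_1(M)=\Z_2$, since otherwise the double cover would be of cyclic type. Hence one of the odd classes bounds.

(3) The boundary map identifies $D_m^*/D_m$ with $H_1(\Sigma)$. For odd $m$, both $f$ and $\partial e_a$ are the unique element of order $2$. For $m=2$, both are the unique non-zero class with zero self-linking. For $m=4$ we re-mark by triality if necessary. For even $m\geq6$, the symmetry of the Dynkin diagram is induced by a diffeomorphism, and $\partial e_a$ is the only non-zero class it fixes. It fixes $f$, since $f$ generates the only cyclic subgroup of index $2$ in $\pi_1(\Sigma)$.
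\end{proof}

The next lemma is the interpolation of \cite[\S5.2]{Fo}, in a form that needs no rate of convergence.

\begin{lemma}\label{lem:glue}
Let $M$ be a smooth ALF space of charge $n$ as above. Let $(h_\nu,\theta_\nu)$ be monopoles of charge $n$ on punctured balls exhausting $\R^3\setminus\{0\}$, symmetric if $M$ is dihedral. Assume that $h_\nu\to1+n/2\rho$ smoothly on compact sets. If $R_\nu\to\infty$ slowly enough, there are closed definite triples which
\begin{itemize}
\item agree with that of $M$ for $\rho\leq R_\nu$, and with that of $(h_\nu,\theta_\nu)$ for $\rho\geq2R_\nu$;
\item differ from $\omega^{(n)}$ by $O(R_\nu^{-3})$ in $C^{20}$ in between.
\end{itemize}
In particular $\|Q-\id\|_{H^4}=O(R_\nu^{-3/2})$. In the dihedral case the gluing map may be composed with $\iota$.
\end{lemma}

\begin{proof}
Fix a large $R$ and work on $R\leq\rho\leq2R$. Choose $1$--forms $\gamma_\nu\to0$ with $d\gamma_\nu=*d(h_\nu-n/2\rho)$, anti-invariant in the dihedral case. Then $\theta_\nu-\gamma_\nu$ is isomorphic to the model connection, uniquely up to a constant rotation. In the dihedral case two of these isomorphisms, differing by $\iota$, intertwine the involutions.

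The cross-section is a rational homology sphere. Hence the triple of $(h_\nu,\theta_\nu)$ becomes $\omega^{(n)}+da_\nu$ with $a_\nu\to0$ smoothly. Take $\omega^{(n)}+d(\phi a+(1-\phi)a_\nu)$, with $a$ as in \eqref{eq:decay} and $\phi$ a cut-off function of $\rho/R$. For $\nu\geq\nu(R)$ the error is $O(R^{-3})$, on a region of volume $O(R^3)$. Now let $R$ grow slowly with $\nu$.
\end{proof}

\section{Sixteen points on a $3$--torus}\label{sec:points}

\subsection{Coordinates near the cusp}
Let $I\subset L$ be a primitive isotropic sublattice of rank $3$. The lattice $I^\perp/I$ is even, unimodular and negative definite of rank $16$. So it is $E_8\oplus E_8$ or $D_{16}^+=D_{16}+\Z\cdot\frac12\sum e_a$. From now on we assume it is $D_{16}^+$.

A \emph{frame} is a set of classes $e_1,\dots,e_{16}\in I^\perp\otimes\Q$ with $e_a\cdot e_b=-\delta_{ab}$ and $e_a\pm e_b\in L$. Frames exist. Given one, $I^\perp$ is generated by $I$, the classes $e_a\pm e_b$, and one class of the form
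\begin{equation}\label{eq:spinor}
\sigma=\tfrac12\sum_a\pm e_a+\tfrac12t,\qquad t\in I.
\end{equation}
The roots in $I^\perp$ are the classes $\pm e_a\pm e_b+t$ with $a\neq b$ and $t\in I$.

Let $\omega$ be a hyperk\"ahler triple of volume $V$. Since $P^\perp$ is negative definite, $\omega$ maps $I_\R$ isomorphically to $\R^3$. The equations
\begin{equation}\label{eq:data}
\omega(I)=2\pi\epsilon\,\Lambda,\qquad V=\pi\epsilon\Vol(\R^3/\Lambda),\qquad\omega(e_a)=2\pi\epsilon\,x_a
\end{equation}
uniquely define a length $\epsilon>0$, a torus $\T=\R^3/\Lambda$ and points $x_a\in\R^3$. A change of frame alters the configuration $\{x_a\}\subset\T/\Z_2$ only by a permutation and a common translation by a point of order at most $2$. We rescale the metric so that $\epsilon=1$. For $\lambda\in\R^3$ we write $T(\lambda)\in I_\R$ for the class with periods $2\pi\lambda$.

\begin{definition}
A \emph{cusp sequence} is a sequence of pairs $(\omega_\nu,I_\nu)$, rescaled in this way, such that $\epsilon_\nu\Lambda_\nu$ converges to a lattice for some numbers $\epsilon_\nu\to0$.
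\end{definition}

The metrics $g_\nu$ of a cusp sequence have volume $V\asymp\epsilon_\nu^{-3}$, and the collapsing metrics are $\epsilon_\nu^2g_\nu$. We often omit the index $\nu$.

\begin{theorem}[Ouyang--Tian \cite{OT}]\label{thm:OT}
If hyperk\"ahler metrics on $X$ converge to a compact $3$--dimensional space, then a subsequence is, after rescaling, a cusp sequence.
\end{theorem}

Indeed, by \cite[Theorem 1.1]{OT} the realisation map of \cite{OO} is continuous on the adjoint Satake compactification of $O(L)\backslash\Gr$. Its values are $3$--dimensional only on the boundary stratum attached to the lattices $I$ above. Convergence to a point of this stratum means that the quadratic forms $|\omega(\cdot)|^2/V$ on $I$ tend to zero and converge up to scale. This is the definition of a cusp sequence.

Fix $I$, a frame and the map $T$. Call a triple $\varpi$ of real cohomology classes \emph{adapted} if $\varpi(T\lambda)=2\pi\lambda$ for all $\lambda$. Its \emph{data} are the points $x_a=\varpi(e_a)/2\pi$ and the symmetric matrix $W_{ij}=\frac12\varpi_i\cdot\varpi_j$. Let $u_1,u_2,u_3$ be the standard basis of $\R^3$. A positive $3$--plane defines a Euclidean norm $\|\cdot\|$ on $L_\R$, by reversing the sign of the intersection form on its orthogonal complement.

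\begin{lemma}\label{lem:move}
\begin{enumerate}
\item All data $(x,W)$ occur. Two adapted triples have the same data if and only if they differ by $\big(T(u_i\times b)\big)_i$ for some $b\in\R^3$.
\item Let $W,W'\geq\frac12V\id$. For every adapted $\varpi$ with data $(x,W)$ there is an adapted $\varpi'$ with data $(x',W')$ such that the planes they span satisfy
\[
V^{1/2}d_\Gr(P,P')\leq C\big(|x-x'|+V^{-1/2}|W-W'|\big),
\]
with $C$ universal.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Prescribing $x$ amounts to prescribing $\varpi$ on $I^\perp$. This leaves the freedom $\varpi_i\mapsto\varpi_i+T(b_i)$, which changes $W_{ij}$ by $\pi(b_i\cdot u_j+b_j\cdot u_i)$.

(2) Interpolate linearly between the two sets of data and integrate
\[
\dot\varpi_i=-2\pi\sum_a(\dot x_a\cdot u_i)\,\big(e_a-T(x_a)\big)+\tfrac1{2\pi}T(\dot Wu_i).
\]
The classes $e_a-T(x_a)$ are orthogonal to $\varpi$, so $\varpi$ has the interpolated data at all times. We have $\|e_a-T(x_a)\|=1$ and $\|T(\lambda)\|\leq CV^{-1/2}|\lambda|$. The plane moves with speed at most $CV^{-1/2}\|\dot\varpi\|$.
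\end{proof}

\begin{lemma}\label{lem:roots}
Let $\Lambda_\nu$ and $V$ be as for a cusp sequence, and let $\varpi_\nu$ be adapted with $W=V\id$. For every $C$ and all large $\nu$, every root $\alpha$ with $|\varpi_\nu(\alpha)|\leq C$ lies in $I^\perp$.
\end{lemma}

\begin{proof}
We have $\|\alpha\|^2=-\alpha\cdot\alpha+|\varpi(\alpha)|^2/V$, which is bounded. By the same formula $I$ has a basis of vectors $t$ with $\|t\|^2=O(\epsilon_\nu)$. The integers $\alpha\cdot t$ satisfy $|\alpha\cdot t|\leq\|\alpha\|\|t\|$, so they vanish for large $\nu$.
\end{proof}

\subsection{Clusters}\label{sec:clusters}
Take a cusp sequence, and let $q_1=0,q_2,\dots,q_8\in\frac12\Lambda$ represent the fixed points of $-1$ on $\T$. Pass to a subsequence along which each distance in $\T/\Z_2$ between two of the $24$ points $q_j,x_a$ is either bounded or tends to infinity. This divides the points into \emph{clusters}. Eight clusters contain a point $q_j$; we call them dihedral and set $z_c=q_j$. The others are cyclic, and for them we let $z_c$ be one of their points.

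After changing the signs of some $e_a$, adding elements of $I$ to them and passing to a subsequence, we have
\[
x_a=z_c+\xi_a^\nu\ \text{ in }\R^3,\qquad\xi_a^\nu\to\xi_a\qquad(a\in c).
\]
Write $Z_c(\xi)$ for $M\big((\xi_a)_{a\in c}\big)$ or $N\big((\xi_a)_{a\in c}\big)$, according to the type of $c$. Let $\chi_c$ be the number of the $24$ points that lie in $c$. For non-degenerate $\xi$ this is the Euler characteristic of $Z_c(\xi)$.

Put $\hat e_a=e_a-T(z_c)$ for $a\in c$. Let $\Phi_c$ consist of the roots $\pm\hat e_a\pm\hat e_b$ if $c$ is dihedral, and of the roots $\hat e_a-\hat e_b$ if $c$ is cyclic, where $a\neq b$ lie in $c$. We regard $\Phi=\bigsqcup_c\Phi_c$ as a fixed root system, embedded in $L$ for each $\nu$. By Lemma \ref{lem:roots}, for every $C$ and all large $\nu$,
\begin{equation}\label{eq:Phi}
\text{every root $\alpha$ with $|\omega_\nu(\alpha)|\leq C$ lies in $\Phi$.}
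\end{equation}

\section{Approximate hyperk\"ahler metrics and their periods}\label{sec:glue}

\begin{definition}
Let $Z_0$ be $\R^4$ or $\R^3\times\R/2\pi\Z$. A sequence of metrics $g_\nu$ on $X$ has \emph{profile} $(Z_c,o_c^\nu)$ over $Z_0$, where $c$ runs over a finite set, if
\begin{itemize}
\item the mutual distances of the points $o_c^\nu\in X$ tend to infinity;
\item $(X,g_\nu,o_c^\nu)$ converges to $Z_c$ in the pointed Gromov--Hausdorff sense;
\item along any subsequence, the limit at points that diverge from all the $o_c^\nu$ is $Z_0$.
\end{itemize}
A sequence of classes in $L$ is \emph{carried by $c$} if it is represented by cycles within bounded distance of $o_c^\nu$.
\end{definition}

For hyperk\"ahler metrics, convergence to a smooth $4$--dimensional limit is automatically smooth \cite{Co,An2}. This section proves the following.

\begin{prop}\label{prop:model}
Let $g_\nu$ be a cusp sequence with clusters as in \S\ref{sec:clusters}. Let $\xi'\in(\R^3)^{16}$ be non-degenerate on each cluster. For large $\nu$ there are hyperk\"ahler metrics $g'_\nu$ on $X$, of the same volume as $g_\nu$, with the following properties.
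\begin{enumerate}
\item They have a profile $(Z_c(\xi'),o_c^\nu)$ over $\R^3\times S^1$, and $\Phi_c$ is carried by $c$.
\item For each $\delta>0$ there are a constant $C_\delta$ and, for large $\nu$, maps $\pi_\nu\colon X\to\T_\nu/\Z_2$ with $C_\delta$--dense image, such that $\pi_\nu(o_c^\nu)=z_c$ and
\begin{equation}\label{eq:coarse}
|d(\pi_\nu p,\pi_\nu p')-d(p,p')|\leq\delta\,d(p,p')+C_\delta .
\end{equation}
\item $\limsup_\nu\ell(g_\nu,g_\nu')\leq C|\xi-\xi'|$, with $C$ universal.
\end{enumerate}
\end{prop}

\subsection{The definite triple}
Put $x_a'=z_c+\xi_a'$. Call $a$ \emph{free} if its cluster is cyclic. Let $M_j=Z_c(\xi')$ for the cluster $c$ of $q_j$, and let $D_{m_j}$ be its type. Let $G$ be the Green's function of $\T_\nu$ with mean zero and singularity $1/2|x|$. By scaling, $|\nabla^lG|\leq C_l\,d(x,0)^{-1-l}$, and $G\to1/2|x|$ smoothly on compact subsets of $\R^3\setminus\{0\}$. Set
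\[
h=1+\sum_{a\text{ free}}\big(G(x-x_a')+G(x+x_a')\big)+\sum_{j=1}^8(2m_j-4)\,G(x-q_j).
\]
The total charge is $2\cdot16-32=0$, so $h$ is harmonic. By \cite[\S4.1]{Fo} it belongs to a symmetric monopole $(h,\theta)$.

Around a cyclic cluster $h$ converges to the potential of $Z_c(\xi')$. Around $q_j$ it converges to the model of charge $2m_j-4$. Far from all clusters it converges to $1$. Fill in the points over $\pm x_a'$ for free $a$, divide by the involution, and insert the spaces $M_j$ by Lemma \ref{lem:glue}, with $R^3=o(V^{1/2})$. We get a closed manifold $X'$ with a closed definite triple $\omega'$. There are two choices for each of the eight gluing maps.

Every sequence of base points has a subsequence along which $(X',\omega')$ converges in $C^{20}_{loc}$ to some $Z_c(\xi')$ or to $\R^3\times S^1$. So the geometry is uniformly bounded, and $\|Q-\id\|_{H^4}\to0$. Proposition \ref{prop:perturb} gives hyperk\"ahler metrics whose distance from the glued metrics tends to zero in $C^1$, and whose period plane is spanned by $[\omega']$. They are not flat, so $X'$ is a K3 manifold.

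These metrics have the required profile. They also satisfy (2), with $\pi_\nu$ the bundle projection, extended by sending a fixed compact core of $M_j$ to $q_j$. Indeed, outside fixed large balls around the $z_c$, this projection is within a factor $1+\delta$ of a Riemannian submersion with fibres of bounded length. The preimages of those balls have bounded diameter.

Since $h$ has mean $1$, formula \eqref{eq:GH} gives
\begin{equation}\label{eq:Gram}
\tfrac12[\omega_i']\cdot[\omega_j']=V\delta_{ij}+O(R^3),\qquad\Vol(X')=V+O(R^3).
\end{equation}
A rescaling by a factor tending to $1$ makes the volume of the hyperk\"ahler metric equal to $V$.

\subsection{The homology of the $4$--manifold}

\begin{lemma}\label{lem:lattice}
For a suitable choice of the eight gluing maps there is an isometry $L\cong H_2(X';\Z)$ under which $[\omega']$ is adapted, with points $x_a'$, and $\Phi_c$ is carried by $c$.
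\end{lemma}

\begin{proof}
Cut $X'$ along the rational homology spheres $\Sigma_j$ at $\rho=3R$, into a circle bundle $X^{\rm gh}$ and the truncated spaces $M_j$. Then $H_2(X';\Z)$ is the kernel of
\[
\partial\colon H:=H_2(X^{\rm gh},\partial X^{\rm gh})\oplus\bigoplus_jH_2(M_j,\Sigma_j)\longrightarrow\bigoplus_jH_1(\Sigma_j).
\]
Moreover $H\otimes\Q=H_2(X';\Q)$, and the summands are orthogonal. The group $H$, the intersection form and the periods do not depend on the gluing maps; only $\partial$ does. We construct classes in $H$, named after the classes in $L_\Q$ to which they will correspond.

\emph{Step 1: a frame.} For $\lambda\in\Lambda$ let $T(\lambda)$ be the class of the torus over a loop in the class $\lambda$. Its periods are $2\pi\lambda$. If $y,y'\in\R^3$ project to singular points of $h$, let $[y,y']\in H$ be the class of the preimage in $X^{\rm gh}$ of a path from $y$ to $y'$. It does not depend on the path, and
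\[
[y,y']+[y',y'']=[y,y''],\qquad[y,y+\lambda]=T(\lambda),\qquad[-y,-y']=-[y,y'].
\]
The last identity holds because the involution reverses the fibres. It follows that $2[0,y]=[-y,y]$. In particular $[0,q_j]=T(q_j)$ rationally. Define
\[
e_a=[0,x_a']\quad\text{for free }a,\qquad e_a=[0,q_j]+\hat e_a\quad\text{for $a$ in the cluster of }q_j.
\]
Here $\hat e_a\in H_2(M_j,\Sigma_j)$ is the class of Lemma \ref{lem:Dm}(3). In both cases $\omega'(e_a)=2\pi x_a'$ and $\partial e_a=f_1$, where $f_j$ is the fibre of $\Sigma_j$. So the classes $e_a\pm e_b$ are integral. Also $w_j=e_1+[0,q_j]$ has $\partial w_j=f_j$.

Curves in general position in a $3$--manifold are disjoint. Hence $I':=T(\Lambda)$ is isotropic and orthogonal to all $e_a$, and distinct $e_a$ are orthogonal. For free $a$, the class $2e_a=[-x_a',x_a']$ is the image of a $(-2)$--sphere in the double cover of $X^{\rm gh}$, whose class is fixed by the deck transformation. So $(2e_a)^2=-4$. Thus $e_a\cdot e_b=-\delta_{ab}$ in all cases.

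The roots in $\Phi_c$ lie in $H_2(M_j)$ if $c$ is dihedral. They are spheres over paths of bounded length if $c$ is cyclic. So they are carried by $c$.

\emph{Step 2: $I'$ is primitive.} Take a basis $\lambda_1,\lambda_2,\lambda_3$ of $\Lambda_\nu$ which converges after rescaling. The $2$--torus spanned by $\lambda_2,\lambda_3$ contains four of the $q_j$. Perturb it symmetrically to miss the free points. Its image in the base of $X^{\rm gh}$ is a sphere with four holes, over which the circle bundle has a section. This section has odd boundary on four of the $\Sigma_j$.

Adding classes from Lemma \ref{lem:Dm}(2), and then some of the $w_j$, we obtain an element of $\ker\partial$. The added classes are orthogonal to $I'$, so this element has intersection number $\pm\delta_{1i}$ with $T(\lambda_i)$. The same works for the other two coordinate tori. Hence $I'$ is primitive.

It follows that $I'^\perp/I'$ is even and unimodular. It contains $D_{16}$, so it is $D_{16}^+$, and $I'^\perp$ contains a class $\sigma'$ of the form \eqref{eq:spinor}.

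\emph{Step 3: the component of $\sigma'$ in each $H_2(M_j,\Sigma_j)$ has odd boundary.} Let $\kappa_j\in H_2(X';\Z_2)$ be the class of the Klein bottle in $\Sigma_j$ over a line of $\RP^2$. The claim is equivalent to $\sigma'\cdot\kappa_j=1$. Represent $w_j$ by a chain bounded by one fibre of this Klein bottle. Twice this chain is closed up by the Klein bottle cut along that fibre. Thus the integral class $2w_j$ reduces to $\kappa_j$ modulo $2$. Finally $\sigma'\cdot2w_j=\sigma'\cdot2e_1=\pm1$.

\emph{Step 4: the choice of gluing maps.} Let $\sigma\in H\otimes\Q$ be given by the same formula \eqref{eq:spinor} as the generator of $I^\perp\subset L$. Rationally, $\sigma-\sigma'$ is an integer combination of the $e_a$, the $[0,q_j]$ and elements of $I'$. Adding this combination to $\sigma'$ lifts $\sigma$ to an element of $H$. Its components in the $M_j$ still have odd boundary, and $\partial\sigma=\sum_{j\in J}f_j$ for some set $J$.

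Compose the gluing map of $M_j$ with $\iota$ for each $j\in J$. By Lemma \ref{lem:Dm}(1), $\partial\sigma=0$ in the new manifold. Steps 1 and 2 apply to this manifold too. So matching the classes $T(\lambda)$ and $e_a$ defines an isometry $I^\perp\to I'^\perp$.

To extend it, choose a complement $D$ of $I$ in $I^\perp$. It is unimodular, so $L=D\oplus D^\perp$. The even unimodular lattice $D^\perp$ of rank $6$ contains $I$ as a primitive isotropic sublattice. It is therefore the hyperbolic lattice $I\oplus I^*$. The same holds in $X'$, and the isometry extends.
\end{proof}

\subsection{The flat connection}
It remains to prove Proposition \ref{prop:model}(3). For $\beta\in\R^3$ choose a closed anti-invariant $1$--form $\tilde\beta$ on $\T$, cohomologous to $\beta\cdot dx$, which vanishes near the free points and on the balls $B(q_j,4R)$. Replace $\theta$ by $\theta+\tilde\beta$. Locally this is a gauge transformation, so all the estimates above hold uniformly in $\beta$.

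The triple changes by $dx_i\wedge\tilde\beta$. These forms have compact support in the punctured torus. There they are Poincar\'e dual to a fixed non-zero multiple of $u_i\times\beta\in\R^3=H_1(\T;\R)$. Pulling back to the circle bundle, we see that $[\omega_i']$ changes by a fixed non-zero multiple of $T(u_i\times\beta)$.

By Lemma \ref{lem:move}(1), we can thus choose $\beta$ so that $[\omega']$ is any prescribed adapted triple with the same data. Choose the one that Lemma \ref{lem:move}(2) associates with $[\omega_\nu]$. Using surjectivity and Torelli, regard the resulting hyperk\"ahler metric as a metric $g'_\nu$ on $X$. By \eqref{eq:Gram},
\[
\ell(g_\nu,g_\nu')\leq C|\xi^\nu-\xi'|+O(V^{-1/2}R^3).
\]
This completes the proof of Proposition \ref{prop:model}. \qed

\section{Rescaled limits of arbitrary sequences}\label{sec:limits}

We first show that profiles survive approximation.

\begin{lemma}\label{lem:limit}
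Let $g_\nu$ be hyperk\"ahler metrics on $X$ whose unit balls have volume at least $v>0$. For each $k$ let $g^k_\nu$ be hyperk\"ahler metrics of the same volumes, with profile $(Z_c^k,o_c^{k,\nu})$ over $Z_0$ and index set independent of $k$. Assume that the $Z_c^k$ are smooth non-flat ALE spaces if $Z_0=\R^4$, and smooth non-flat ALF spaces of Euler characteristic $\chi_c$ otherwise. Assume also that
\[
\lim_{k\to\infty}\limsup_{\nu\to\infty}\ell(g_\nu,g_\nu^k)=0 .
\]
Then, after passing to subsequences in $\nu$ and $k$, the sequence $g_\nu$ has a profile $(Z_c,o_c^\nu)$ over $Z_0$, and the following holds.
\begin{enumerate}
\item There are $\delta_k\to0$ and, for large $\nu$, $\delta_k$--isometries $(X,g_\nu^k)\to(X,g_\nu)$ sending $o_c^{k,\nu}$ to within a distance of $o_c^\nu$ that is bounded in $\nu$.
\item $Z_c$ is the unique pointed limit of the spaces $Z_c^k$ other than $Z_0$.
\item Classes carried by $c$ for $g_\nu^k$ are carried by $c$ for $g_\nu$.
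\item In the ALF case, $\lim_{R\to\infty}\liminf_\nu\int_{B(o_c^\nu,R)}|\Rm_{g_\nu}|^2\geq8\pi^2\chi_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is a universal $\delta_0>0$ such that no $Z_c^k$ is $\delta_0$--isometric to $Z_0$. In the ALE case such a map would make $\R^4/\Gamma$, with $\Gamma\neq1$, bi-Lipschitz to $\R^4$ with constant close to $1$, which volumes rule out. In the ALF case, compose it with the projection to $S^1$. Winding numbers along finely subdivided loops would then define a non-zero homomorphism from the finite group $\pi_1(Z_c^k)$ to $\Z$.

By Proposition \ref{prop:stable}(1), the unit balls of $g_\nu^k$ have volume at least $v/512$ for large $k$ and $\nu\geq\nu(k)$. So we can apply the proposition with $g_0=g_\nu^k$, $g_1=g_\nu$ and uniform constants. We obtain $\delta_k$--isometries $F_\nu^k$ with $\delta_k\to0$. Let $y_c^k$ be the sequence of points $F^k_\nu(o_c^{k,\nu})$. Pass to a diagonal subsequence along which the pointed limits at all $y_c^k$ exist, and each distance $d(y_c^k,y_{c'}^{k'})$ is bounded or tends to infinity.

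Suppose that $y_c^k$ diverges from $y_{c'}^{k'}$ for all $c'$. Then the limit at $y_c^k$ is $C\delta_k$--isometric to $Z_c^k$ and $C\delta_{k'}$--isometric to $Z_0$. This is impossible for large $k,k'$. So, up to bounded distance, the families $(y_c^k)_c$ differ only by permutations. Keep a subsequence of $k$ along which they agree, and let $o_c^\nu$ be $y_c^k$ for its first member. This gives (1).

A limit at points diverging from all $o_c^\nu$ is $C\delta_k$--isometric to the homogeneous space $Z_0$ for all $k$, so it is $Z_0$. Thus $g_\nu$ has a profile. By a diagonal argument, $Z_c$ converges to $Z_0$ at infinity. It is $C\delta_k$--isometric to $Z_c^k$, and so differs from $Z_0$. This gives (2).

For (3) and (4) fix $k$, and let $\Omega$ be the $g_\nu^k$--ball of radius $R+1$ around $o_c^{k,\nu}$. Take $R$ so large that, for large $\nu$:
\begin{itemize}
\item the ball of radius $R$ contains the given cycles;
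\item in the ALF case, this ball has energy at least $8\pi^2\chi_c-1/k$;
\item the closed annulus between the radii $R$ and $R+1$ lies in the set $U$ of Proposition \ref{prop:stable}(2).
\end{itemize}
For $x\in U$ and large $k$ we have $d_{g_\nu}(x,F^k_\nu x)\leq1$. So $\partial\Omega$ stays at bounded $g_\nu$--distance from $o_c^\nu$. The volume of $\Omega$ is bounded, while unit balls of $g_\nu$ have volume at least $v$. Hence every point of $\Omega$ is at bounded $g_\nu$--distance from $\partial\Omega$. This proves (3). For (4), apply Proposition \ref{prop:stable}(2) to a cut-off function across the annulus, and let $k\to\infty$.
\end{proof}

Let $\Psi$ be an irreducible ADE root system and $\zeta$ a linear map from its span to $\R^3$. We write $Y(\Psi,\zeta)$ for Kronheimer's ALE orbifold with periods $\zeta$ \cite{Kr}. It depends continuously on $\zeta$, and it is smooth exactly when $\zeta$ vanishes on no root. Every smooth non-flat hyperk\"ahler ALE space is of this form and is determined by its periods.

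\begin{theorem}\label{thm:precise}
Let $m\leq16$ and let $\xi\in(\R^3)^m$ be degenerate. As non-degenerate $\xi'$ tend to $\xi$, the spaces $M(\xi')$ have a unique pointed limit other than $\R^3\times S^1$. It is a hyperk\"ahler orbifold, which we denote by $M(\xi)$ and call an ALF orbifold of type $D_m$.

Let $g_\nu$ be a cusp sequence, with clusters as in \S\ref{sec:clusters}. After passing to a subsequence the following holds.
\begin{enumerate}
\item $g_\nu$ has a profile $(Z_c(\xi),o_c^\nu)$ over $\R^3\times S^1$, and $\Phi_c$ is carried by $c$.
\item $g_\nu$ satisfies statement \textup{(2)} of Proposition \ref{prop:model}. In particular $\epsilon_\nu^2g_\nu$ converges to the limit of $\epsilon_\nu\T_\nu/\Z_2$. For $1\ll r_\nu\ll\epsilon_\nu^{-1}$ the pointed limits of $r_\nu^{-2}g_\nu$ are $\R^3$ and $\R^3/\Z_2$.
\item For each cluster,
\[
\lim_{R\to\infty}\liminf_{\nu\to\infty}\int_{B(o_c^\nu,R)}|\Rm|^2=8\pi^2\chi_c ,
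\]
and these contributions exhaust the energy of $g_\nu$.
\item Let $r_\nu\to0$. Pass to a subsequence along which, for each $\alpha\in\Phi$, the vector $r_\nu^{-2}\omega_\nu(\alpha)$ either tends to infinity or has a limit $\zeta(\alpha)$. Let $\Psi_1,\dots,\Psi_s$ be the irreducible components of the system $\Psi$ of roots of the second kind. Then a subsequence of $r_\nu^{-2}g_\nu$ has a profile over $\R^4$ consisting of the spaces $Y(\Psi_i,\zeta)$, and $\Psi_i$ is carried by $i$.
\end{enumerate}
Conversely, let $\Lambda_\nu$ be lattices such that $\epsilon_\nu\Lambda_\nu$ converges for some $\epsilon_\nu\to0$, and let $x^\nu_1,\dots,x^\nu_{16}$ be distinct points of $\T_\nu/\Z_2$. For large $\nu$ these are the data \eqref{eq:data} of a cusp sequence.
\end{theorem}

Two cycles representing the same root must intersect. So the statements about carried classes also locate the bubbles: the bubble tree is the tree of the root systems $\Psi_i\subset\Phi_c$, ordered by scale and inclusion.

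\begin{proof}
\emph{Step 1: the unit balls of $g_\nu$ have volume bounded below.} Apply Proposition \ref{prop:model} with one fixed $\xi'$. Then $\ell(g_\nu,g_\nu')$ is bounded by some $\ell_1$. In each $Z_c(\xi')$ and in $\R^3\times S^1$, all balls of radius $\rho\geq1$ have volume at least $2a\rho^3$, for some $a>0$. So for fixed $\rho$ and large $\nu$ the unit balls of $\rho^{-2}g_\nu'$ have volume at least $a/\rho$. On the other hand,
\[
\ell(\rho^{-2}g_\nu,\rho^{-2}g_\nu')\leq\ell_1/\rho^2 .
\]
For large $\rho$, Proposition \ref{prop:stable}(1) applies with $\delta=1$. It bounds the volume of the $\rho$--balls of $g_\nu$ from below, and Bishop--Gromov does the same for the unit balls.

\emph{Step 2: the ALF bubbles.} Choose non-degenerate $\xi^k\to\xi$ and let $g^k_\nu$ be given by Proposition \ref{prop:model}. Lemma \ref{lem:limit} yields a profile $(Z_c,o_c^\nu)$ in which $c$ carries $\Phi_c$. Here $Z_c$ is the unique non-trivial limit of a subsequence of $Z_c(\xi^k)$. It is a hyperk\"ahler orbifold by \cite{An1,BKN}. On non-degenerate clusters we take $\xi^k=\xi$, and then $Z_c=Z_c(\xi)$. The same equality holds on cyclic clusters, by the explicit formula.

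Let $c$ be dihedral and degenerate. Then $\Phi_c$ contains a root $\alpha$. Repeat the argument along the subsequence just obtained, with any other approximating sequence. The new base points also carry $\alpha$. Since $\alpha\cdot\alpha\neq0$, they stay at bounded distance from $o_c^\nu$, and the limit is again $Z_c$. Hence $Z_c$ is the only limit of the spaces $M(\xi')$, $\xi'\to\xi$, other than $\R^3\times S^1$. By Step 5 below, every $\xi$ with $m\leq16$ occurs in some cusp sequence. This proves the first assertion of the theorem and (1).

Statement (2) follows by composing the maps of Proposition \ref{prop:model}(2) with inverses of those of Lemma \ref{lem:limit}(1), for $k$ large depending on $\delta$. Statement (3) follows from Lemma \ref{lem:limit}(4), since $\sum_c\chi_c=24=\chi(X)$.

\emph{Step 3: statement \textup{(4)} when $\zeta$ vanishes on no root of $\Psi$.} By Step 1 and Bishop--Gromov, every limit of $g_\nu$ at scales tending to zero has Euclidean volume growth. It also has finite energy. If it is smooth, it is therefore $\R^4$ or one of Kronheimer's spaces \cite{BKN,Kr}.

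Suppose that $r_\nu^2\max|\Rm_{g_\nu}|$ is unbounded. Rescaling at a maximum gives a smooth non-flat ALE space. Its roots give roots of $L$ with periods $o(r_\nu^2)$. This contradicts \eqref{eq:Phi} and the assumption on $\zeta$. So $r_\nu^{-2}g_\nu$ has bounded geometry. Each non-flat ALE space has energy at least $12\pi^2$. Hence a subsequence has a profile over $\R^4$ consisting of finitely many smooth ALE spaces $Y_i$. The lattice $\bigoplus_iH_2(Y_i)$ embeds in $L$, and by \eqref{eq:Phi} its roots lie in $\Psi$.

Conversely let $\alpha\in\Psi$. Use the complex structure whose K\"ahler form points in the direction of $\omega_\nu(\alpha)$. Then $\alpha$ has type $(1,1)$ and positive degree. By Riemann--Roch it is the class of an effective divisor, whose area for $r_\nu^{-2}g_\nu$ is bounded. By the monotonicity formula, its irreducible components have bounded diameter. A component diverging from all the base points would lie in a topological ball, which is impossible for a compact holomorphic curve. So $\alpha\in\bigoplus_iH_2(Y_i)$. Being a root, it lies in one summand.

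Thus the root systems of the $Y_i$ are the components of $\Psi$, and their periods are given by $\zeta$. By Kronheimer's theorem $Y_i=Y(\Psi_i,\zeta)$.

\emph{Step 4: statement \textup{(4)} in general.} Choose generic $y^k\to0$ in $(\R^3)^{16}$. Use Lemma \ref{lem:move}(2), with $W'=W$, to move each $x_a$ by $r_\nu^2y_a^k$. This keeps the clusters and $\Psi$, and replaces $\zeta$ by maps $\zeta^k\to\zeta$ that vanish on no root of $\Psi$. By Lemma \ref{lem:roots} the new planes are orthogonal to no root for large $\nu$. So they come from cusp sequences $g_\nu^k$, and
\[
\ell(r_\nu^{-2}g_\nu,r_\nu^{-2}g_\nu^k)\leq C|y^k| .
\]
Apply Step 3 to each $g_\nu^k$ along a diagonal subsequence. Then apply Lemma \ref{lem:limit} with $Z_0=\R^4$. Since $Y(\Psi_i,\zeta^k)\to Y(\Psi_i,\zeta)$, this proves (4).

\emph{Step 5: the converse.} Lemma \ref{lem:move}(1) gives adapted classes with the prescribed points and $W=\pi\Vol(\T_\nu)\id$. Since the points are distinct in $\T_\nu/\Z_2$, no root of $I^\perp$ has vanishing periods. By Lemma \ref{lem:roots}, neither does any other root when $\nu$ is large. Surjectivity of the period map concludes the proof.
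\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:OT}, a subsequence is a rescaling of a cusp sequence. By Theorem \ref{thm:precise}(2) and convergence of the diameters, the scale factors given by \eqref{eq:data} can serve as the numbers $\epsilon_\nu$. All the assertions now follow from Theorem \ref{thm:precise}. For the curvature measure, recall that $\chi_c$ counts the points of the cluster $c$. For the ALE bubbles, note that the irreducible subsystems of $\Phi$ have type $A$ or $D$.
\end{proof}

By the $\varepsilon$--regularity theorem of Cheeger--Tian \cite[Theorem 0.8]{CT}, the curvature is locally uniformly bounded away from the $24$ limit points. Its maximum is determined as well.

\begin{corollary}
In Theorem \ref{thm:main} let $d_\nu=\min_{a\neq b}d(x_a^\nu,x_b^\nu)$. Then
\[
\max_X|\Rm_{g_\nu}|\asymp\frac{1}{\epsilon_\nu\min\{\epsilon_\nu,d_\nu\}} .
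\]
\end{corollary}

\begin{proof}
Rescale by $r_\nu^2=\epsilon_\nu\min\{\epsilon_\nu,d_\nu\}$. By parts (1) and (4) of Theorem \ref{thm:precise}, every subsequence has a further subsequence along which all pointed limits are smooth and at least one is not flat.
\end{proof}

\begin{remark*}
If $d_\nu/\epsilon_\nu$ is bounded below, we can take $\xi'=\xi$ in Proposition \ref{prop:model}. After a fixed rescaling, Proposition \ref{prop:stable}(2) then applies with $U=X$. So the given metrics are globally $(1+o(1))$--bi-Lipschitz to the glued metrics of Section \ref{sec:glue}.
\end{remark*}

\section{The ALF spaces that occur as bubbles}\label{sec:18}

In this section we prove Theorem \ref{thm:18}.

\subsection{The obstruction}
Let the ALF space $M$ be a pointed limit of $(X,g_\nu)$, and suppose that $b_2(M)\geq19$. The convergence is smooth, so the negative definite lattice $H_2(M)$ embeds in $L$. Hence $b_2(M)=19$.

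There are finitely many such embeddings up to $O(L)$, because the orthogonal complement is a definite lattice of rank $3$ and bounded discriminant. So we may assume that the embedding is fixed. The periods on $H_2(M)$ are bounded and the volume tends to infinity. Therefore $P(g_\nu)$ converges in $\Gr$ to $H_2(M)^\perp\otimes\R$.

Metrics with convergent periods do not collapse when rescaled to unit diameter \cite{KT,An3}; see also \cite[Proposition 6.7]{OO}. By Bishop--Gromov, $M$ then has Euclidean volume growth. This is a contradiction.

\subsection{The construction}
The space $\R^3\times S^1$ already occurs in Theorem \ref{thm:main}. So let $M$ have type $A_{k-1}$ with $1\leq k\leq19$, or type $D_m$ with $m\leq18$. There are elliptic K3 surfaces with a section whose singular fibres are $I_{19}+5I_1$, respectively $I_{14}^*+4I_1$ \cite{Sh}. In the cyclic case take the first and set $N=19$. In the dihedral case take the second and set $N=28$. Let $s\to\infty$ be a parameter and put $K=se^{s/N}$.

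\emph{The semi-flat triple.} Away from the singular fibres there are local holomorphic coordinates $u$ on the base and $w\in\C/(\Z+\tau(u)\Z)$ on the fibres, in which the section is $w=0$ and the holomorphic $2$--form is $\Omega=du\wedge dw$. Put
\[
x_1+ix_2=z=Ku,\qquad w=\frac{\varphi}{2\pi}-\frac{\tau x_3}{s},
\]
\[
h^{\rm sf}=\frac{2\pi}{s}\operatorname{Im}\tau,\qquad\theta^{\rm sf}=d\varphi-\frac{2\pi}{s}\operatorname{Re}\tau\,dx_3 .
\]
This is a monopole. Its triple is
\[
\omega_1+i\omega_2=2\pi K\,\Omega,\qquad\omega_3=dx_3\wedge d\varphi+h^{\rm sf}dx_1\wedge dx_2 ,
\]
which is the globally defined semi-flat triple of \cite{GSVY}. Over a compact set of regular values, its metric is locally $K^2/s$ times a fixed metric, and the shortest loops in the fibres have length of order $s^{1/2}$. So the geometry there is uniformly bounded.

Near a fibre of type $I_n$ we can choose $u$ to be a coordinate on a disc, with $\tau-\frac{n}{2\pi i}\log u$ holomorphic. Near the fibre $I_{14}^*$ the same holds with $n=28$ on the branched double cover, whose deck transformation is $(u,w)\mapsto(-u,-w)$; see \cite{GW,CVZ}. Fix $u_0$ such that $\operatorname{Im}\tau\geq1$ for $0<|u|\leq3u_0$. We get a monopole over $\{0<|z|<3u_0K\}\times\R/s\Z$ with
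\[
h^{\rm sf}=\frac nN-\frac ns\log\frac{|z|}{s}+\frac1sH(z/K),
\]
where $H$ is a fixed harmonic function on the disc.

\emph{The singular fibres.} Let $G_1$ be the harmonic function on $\C\times\R/\Z$ with one singularity, of charge $1$ at the origin, such that $G_1+\log|z|=O(e^{-|z|})$ at infinity. Put $G_s(x)=s^{-1}G_1(x/s)$. Choose distinct $t_i\in\R/\Z$ and integers $c_i$ with
\begin{equation}\label{eq:charges}
\sum c_i=n,\qquad\sum c_i\,(t_i+\tfrac12)\in\Z,
\end{equation}
as follows.
\begin{itemize}
\item For $I_1$ take one unit charge at $t=\frac12$.
\item For $I_{19}$ take one charge $k$ and $19-k$ unit charges. Translate all the $t_i$ by a common amount to satisfy \eqref{eq:charges}.
\item For $I_{14}^*$ take the charges $2m-4$ and $2(18-m)-4$ at $t=0$ and $t=\frac12$.
\end{itemize}
The function
\[
\psi=\frac ns\log\frac{|z|}{s}+\sum_ic_i\,G_s(z,x_3-st_i)
\]
is harmonic for $z\neq0$ and has mean zero on the $x_3$--circles. Let $\partial_3^{-1}$ denote the primitive of mean zero along these circles. Set
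\[
h=h^{\rm sf}+\psi,\qquad\theta=\theta^{\rm sf}-\partial_3^{-1}\big(|z|\,\partial_{|z|}\psi\big)\,d\arg z .
\]
Then $d\theta=*dh$, and $h$ extends across $z=0$ except for charges $c_i$ at the points $x_3=st_i$.

We check that $\theta$ extends too. Consider a loop around $z=0$ on which $|z|$, $x_3$ and $\operatorname{Re}w$ are constant. The integral of $\theta^{\rm sf}$ over it is $2\pi nx_3/s$. As $z\to0$, the function $\partial_3^{-1}(|z|\,\partial_{|z|}\psi)$ tends to $\sum c_i\big(\{x_3/s-t_i\}-\frac12\big)$, where $\{\cdot\}$ is the fractional part. So the holonomy of $\theta$ tends to $2\pi\sum c_i(t_i+\frac12)$ modulo $2\pi$, which vanishes by \eqref{eq:charges}. Hence the bundle and the connection extend across the axis, away from the charges. For $I_{14}^*$ the function $\psi$ is even, so the monopole is symmetric.

For $|z|\leq s$ we have $h=n/N+\sum c_i/2\rho_i+O(1/s)$, with corresponding bounds on derivatives, where $\rho_i$ is the distance to the $i$th charge. At the distinguished fibre $n/N=1$. So Lemma \ref{lem:glue} lets us insert $M$ there. In the dihedral case we also insert any $D_{18-m}$ space at the second fixed point. The remaining unit charges are filled in by points.

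For $s\leq|z|\leq3u_0K$ we have $C^{-1}s^{-1}\leq h\leq C$ and $|\nabla^lh|\leq C_ls^{-1}|z|^{-l}$ for $l\geq1$, in the flat metric. So the curvature and its derivatives tend to zero there. The two circles have lengths $2\pi h^{-1/2}\geq C^{-1}$ and at least $C^{-1}s^{1/2}$. The geometry is again uniformly bounded.

\emph{The error.} On $u_0K\leq|z|\leq2u_0K$, the difference between the triple of $(h,\theta)$ and the semi-flat triple is closed, is pulled back from the base, and has mean zero in $x_3$. Applying $\partial_3^{-1}$ to its contraction with $\partial/\partial x_3$ gives a primitive, which we cut off. The resulting error in $H^4$ is $O(K^Ce^{-u_0K/s})$. This tends to zero, because $K/s=e^{s/N}$.

We have constructed closed $4$--manifolds with closed definite triples of uniformly bounded geometry, with $\|Q-\id\|_{H^4}\to0$, which contain larger and larger compact subsets of $M$. By Proposition \ref{prop:perturb} they carry hyperk\"ahler metrics converging to $M$. These metrics are not flat, so the manifolds are K3 surfaces. This completes the proof of Theorem \ref{thm:18}. \qed

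\end{document}
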